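\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\fm{\mathfrak m}
\def\fp{\mathfrak p}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\def\rank{\operatorname{rank}}
\def\indeg{\operatorname{indeg}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Tor{\operatorname{Tor}}
\def\Proj{\operatorname{Proj}}
\def\id{\operatorname{id}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{assumptions}[equation]{Assumptions}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title[Ranks of Semistable Bundles on Complete Intersections]
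{Twisted Periodic Complexes and the Ranks of Semistable
Cohen-Macaulay Bundles on Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the ranks of the terms of a doubly infinite graded free
complex that is contractible off the irrelevant ideal and has a cycle
that is non-trivial over the residue field.

As an application, we show that a non-split, semistable, arithmetically
Cohen-Macaulay bundle on a smooth complete intersection of dimension $m$,
defined by $c$ forms of degree at most $d$, has rank at least
$2^{m/2}/(dm^3)^{3c}$. The same holds for simple bundles, and the characteristic
is arbitrary. For a fixed multidegree, this is the growth rate that Buchweitz,
Greuel and Schreyer conjectured for hypersurfaces, up to a polynomial factor.
The exponent $m/2$ is optimal.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

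The subject of this paper is the rank of a non-free maximal Cohen-Macaulay (MCM)
module over a graded complete intersection. By the latter we mean a ring
$R = S/(f_1, \dots, f_c)$, where $S$ is a standard graded polynomial ring over a
field $k$ and $f_1, \dots, f_c$ is a regular sequence of forms of degrees
$d_1 \geq \dots \geq d_c \geq 2$. When $X = \Proj R$ is smooth of dimension
$m \geq 1$, graded MCM modules correspond to {\em arithmetically Cohen-Macaulay}
(ACM) bundles. These are the vector bundles $\cE$ on $X$ with $H^i(X, \cE(t)) = 0$
for $0 < i < m$ and all $t$. We call $\cE$ {\em split} if it is a sum of line
bundles $\cO_X(t)$.

Buchweitz, Greuel and Schreyer \cite{BGS} conjectured in 1987 that a non-split ACM
bundle on a smooth hypersurface of dimension $m$ satisfies
\begin{equation} \label{EBGS}
\rank \cE \geq 2^{\lfloor (m-1)/2 \rfloor}.
\end{equation}
Equality holds for spinor bundles on quadrics. Bruns \cite{Bruns} proved a lower
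bound that is linear in $m$. The conjecture has been studied in low rank
\cite{MRR, RT}, for generic polynomials of given strength \cite{ErmanMF}, and in
relation to sheaf cohomology \cite{BW}.

More is known for Ulrich bundles, which form a special class of semistable ACM
bundles. Bl\"aser, Eisenbud and Schreyer \cite{BES} and Lopez, Raychaudhury and
Takahashi \cite{LRT} give lower bounds of order $\sqrt m$ and $m$, respectively, on
hypersurfaces. Lopez and Raychaudhury \cite{LR} treat ranks at most three on
complete intersections. Divisibility constraints on the ranks of Ulrich bundles
appear in \cite{KObs, UlrichCI}, and those of \cite{KObs} yield the conjectured
bound for Ulrich bundles on complex hypersurfaces of even degree.

Here we obtain the conjectured rate of growth for all semistable ACM bundles, on
complete intersections as well as on hypersurfaces. As in Walker's work on the
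higher Herbrand difference \cite{Walker}, we pass from a module over $R$ to a matrix
factorization and study the identity element of its twisted two-periodic
endomorphism complex. In \cite{Walker} the image of this element under a trace map
is the Chern character, which may well vanish. We work with the identity element
itself, and only the following property of it is used.

Let $\fm$ be the irrelevant ideal of $R$. A {\em pointed complex} is a possibly
unbounded, homologically indexed complex $A$ of finitely generated graded free
$R$-modules such that
\begin{itemize}
\item $A_\fp$ is contractible for each homogeneous prime $\fp \neq \fm$, and
\item $A_0$ contains a cycle of internal degree $0$ whose class in
$H_0(A \otimes_R k)$ is non-zero.
\end{itemize}
Our technical result is that a pointed complex must be large if the degrees of
its generators stay near a line.

\begin{thm} \label{IntroThm1}
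Let $R$ be a graded complete intersection of dimension $m+1$ and let $A$ be a pointed
complex over $R$. Let $\delta > 0$ be a real number and $u$ an integer with
$1 \leq u \leq m/4$. Suppose that, for all $j$, every element of a homogeneous basis
of $A_j$ has degree between $(j-u)\delta$ and $(j+u)\delta$. Then
$$
\rank A_{\lfloor m/2 \rfloor + u} \; \geq \; \frac{2^m}{(26\,\delta)^u}
\left(\frac{u}{m}\right)^{6u}.
$$
\end{thm}

We deduce from it a bound for an arbitrary non-free graded MCM module, which
weakens as the module becomes more unstable; see Theorem \ref{MainThm}. Its principal
consequence is the following. Semistability always refers to slope with respect to
$\cO_X(1)$, and $\cE$ is {\em simple} if $\End(\cE) = k$.

\begin{thm} \label{IntroThm2}
Let $k$ be an algebraically closed field and let $X \subseteq \bP^{m+c}_k$ be a smooth
complete intersection of dimension $m \geq 1$ and multidegree
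$d_1 \geq \dots \geq d_c \geq 2$. Let $\cE$ be a non-split ACM bundle on $X$. If
$\cE$ is semistable, or is simple, or $\bigoplus_t H^0(X, \cE(t))$ is generated in a
single degree, then
$$
\rank \cE \; \geq \; \frac{2^{m/2}}{(d_1 m^3)^{3c}}.
$$
\end{thm}

On a hypersurface of degree $d$ this reads $\rank \cE \geq 2^{m/2}/(d^3m^9)$.
Example \ref{ex:sharp} shows that the base $\sqrt 2$ cannot be raised. We also show
that, for a fixed multidegree, a non-split ACM bundle whose rank is exponentially
smaller than $2^{m/2}$ has Harder-Narasimhan slopes spread over an interval whose
length is at least a constant multiple of $m$ (Corollary \ref{cor:unstable}).

These results do not prove the conjecture \eqref{EBGS}. They lose a polynomial
factor, which depends on the degrees, and they say nothing about sufficiently
unstable bundles.

Several of our tools come from Boij-S\"oderberg theory. The line bundles on
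$(\bP^1)^m$ used below are those from which Eisenbud and Schreyer \cite{ES} construct
supernatural bundles. The pairing of a free complex with such bundles, and its transfer
to other rings by means of an Ulrich module, are found in \cite{ES, EE}. Erman
\cite{ErmanBEH} used that theory to bound the Betti numbers of modules of small
regularity. Here the complex has no first term, and the distinguished cycle takes
the place of one. The classes that the identity of an ACM bundle determines in the
higher cohomology of its endomorphism bundle were exploited by Mohan Kumar, Rao and
Ravindra \cite{MRR}.

\section{Pointed complexes}

This section contains the proof of Theorem \ref{IntroThm1}. Matrix factorizations do
not enter until the next section. Neither the hypotheses nor the conclusion of the
theorem are affected by a field extension, so we may work in the following setting.

\begin{assumptions} \label{assume1}
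In this section,
\begin{itemize}
\item $k$ is an infinite field,
\item $R$ is a graded complete intersection over $k$ of dimension $m+1 \geq 2$, and
\item $T = k[y_0, \dots, y_m] \subseteq R$ is generated by a system of parameters
consisting of linear forms.
\end{itemize}
\end{assumptions}

By a theorem of Herzog, Ulrich and Backelin \cite{HUB}, $R$ has a graded Ulrich
module. That is, there is a graded $R$-module $U$ such that $U \cong T^{\rho}$ as a
graded $T$-module, for some $\rho \geq 1$. We fix one.

\subsection{Line bundles on a product of lines}

Let $B = (\bP^1_k)^m$. Multiplication of binary linear forms defines a finite flat
morphism
$$
\sigma: B \to \bP^m_k = \Proj T
$$
with $\sigma^* \cO(1) = \cO_B(1, \dots, 1)$. We write $(t)$ for the twist by
$\cO_B(t, \dots, t)$.

Given integers $0 < x_1 \leq \dots \leq x_m$, set
$$
\cL = \cO_B(x_1 - 1, \dots, x_m - 1),
$$
and put $x_0 = -\infty$ and $x_{m+1} = \infty$. The cohomology of
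$\cO_{\bP^1}(x-1-t)$ has dimension $|x-t|$. It lies in degree $0$ if $t < x$ and in
degree $1$ if $t > x$. For $1 \leq j \leq m+1$, the K\"unneth formula therefore gives
\begin{equation} \label{EKunneth}
\dim_k H^{j-1}(B, \cL(-t)) =
\begin{cases}
\prod_{i=1}^m |x_i - t| & \text{if $x_{j-1} < t < x_j$,} \\
0 & \text{otherwise.}
\end{cases}
\end{equation}

\subsection{The basic inequality}

\begin{prop} \label{prop:basic}
Let $A$ be a pointed complex, and write $A_j = \bigoplus_t R(-t)^{b_{j,t}}$. For all
integers $0 < x_1 \leq \dots \leq x_m$, we have
\begin{equation} \label{EBasic}
1 \; \leq \; \sum_{j=1}^{m+1} \;
\sum_{\substack{t \geq j \\ x_{j-1} < t < x_j}} b_{j,t}
\prod_{i=1}^m \frac{|x_i - t|}{x_i}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:minimal}, we may replace $A$ by a homotopy equivalent minimal
complex without increasing any $b_{j,t}$. The distinguished cycle $z \in A_0$ is then
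part of a homogeneous basis.

The complex $A \otimes_R U$ consists of graded free $T$-modules. Its homology modules
have finite length, because $A_\fp$ is contractible for each homogeneous prime
$\fp \neq \fm$. Let $\cA$ be obtained from $A \otimes_R U$ by sheafifying on $\bP^m_k$,
pulling back along $\sigma$, and tensoring with $\cL$. Then $\cA$ is an exact complex
on $B$ with
$$
\cA_j = \bigoplus_t \cL(-t)^{\rho\, b_{j,t}}.
$$
The submodule $z \otimes U$ gives a summand $\cL^\rho$ of $\cA_0$ that is annihilated
by the differential. Put $V = H^0(B, \cL^\rho)$, a vector space of dimension
$\rho\, x_1 \cdots x_m$.

Write $\cA_{[0,j]}$ for the bounded complex $\cA_j \to \dots \to \cA_0$. We claim
that the map
\begin{equation} \label{EZero}
V \to \bH^0(B, \cA_{[0,m+1]})
\end{equation}
is zero. The only homology sheaves of $\cA_{[0,m+1]}$ are $\cH_0$ and $\cH_{m+1}$.
Since $H^{m+1}(B, \cH_{m+1}) = 0$, the target of \eqref{EZero} embeds in
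$H^0(B, \cH_0)$. By exactness of $\cA$, the subsheaf $\cL^\rho$ lies in the image of
$\cA_1$, and so it maps to zero in $\cH_0$. This proves the claim.

Let $A'_j \subseteq A_j$ be spanned by the basis elements of degree less than $j$.
The entries of the differential of $A$ have positive degree, so $A'$ is a subcomplex.
Let $\overline{\cA}$ be the quotient of $\cA$ obtained by applying the construction
above to $A/A'$. Thus
$$
\overline{\cA}_j = \bigoplus_{t \geq j} \cL(-t)^{\rho\, b_{j,t}}.
$$
Consider the maps
$$
V \to \bH^0(B, \overline{\cA}_{[0,0]}) \to \bH^0(B, \overline{\cA}_{[0,1]})
\to \dots \to \bH^0(B, \overline{\cA}_{[0,m+1]}).
$$
The first is injective, since $z$ remains a basis element of $A_0/A'_0$. The composite
of all of them factors through \eqref{EZero} and so vanishes. The quotient
$\overline{\cA}_{[0,j]}/\overline{\cA}_{[0,j-1]}$ is $\overline{\cA}_j$, placed in
homological degree $j$. Hence the kernel of
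$\bH^0(B, \overline{\cA}_{[0,j-1]}) \to \bH^0(B, \overline{\cA}_{[0,j]})$ is a quotient
of $H^{j-1}(B, \overline{\cA}_j)$. It follows that
$$
\dim_k V \leq \sum_{j=1}^{m+1} \dim_k H^{j-1}(B, \overline{\cA}_j).
$$
Now apply \eqref{EKunneth} and divide by $\rho\, x_1 \cdots x_m$.
\end{proof}

\begin{ex}
Let $A$ be the Koszul complex on $y_0, \dots, y_m$, and take
$(x_1, \dots, x_m) = (1, \dots, p, p+2, \dots, m+1)$. Only the term $j = t = p+1$
contributes to \eqref{EBasic}, which becomes $\rank A_{p+1} \geq \binom{m+1}{p+1}$.
So equality can occur.
\end{ex}

\subsection{Proof of Theorem \ref{IntroThm1}}

We imitate the example. Put $h = \lfloor m/2 \rfloor$ and $p = h + u - 1$. Since
$1 \leq u \leq m/4$, we have $u \leq p < m$ and $h + 2u \leq m$. Define
$$
x_i =
\begin{cases}
\max\{\, i, \; \lceil (i-u)\delta \rceil \,\} & \text{if $1 \leq i \leq p$,} \\
\lfloor (i+1+u)\delta \rfloor & \text{if $p < i \leq m$.}
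\end{cases}
$$
Suppose first that $x_p \leq x_{p+1}$, as is automatic when $\delta \geq 1$. The
sequence is then positive and non-decreasing, so \eqref{EBasic} applies.

Let $b_{j,t} \neq 0$ with $t \geq j$. If $j \leq p$, then $t \geq x_j$, because $t$ is
an integer that is at least $(j-u)\delta$. If $j \geq p+2$, then
$t \leq \lfloor (j+u)\delta \rfloor = x_{j-1}$. So only $j = p+1 = h+u$ contributes to
\eqref{EBasic}, and the values of $t$ that occur satisfy
$$
x_p < t < x_{p+1} \quad \text{and} \quad h\delta \leq t \leq (h+2u)\delta \leq m \delta.
$$
For such $t$ we estimate $\prod_i |x_i - t|/x_i$ in three ranges.

For $1 \leq i \leq u$, we use $x_i \geq i$. These factors have product at most
$$
\frac{(m\delta)^u}{u!} \leq \left(\frac{em\delta}{u}\right)^u.
$$

For $i = u + l$ with $1 \leq l \leq h-1$, we use $x_i \geq l\delta$. These factors have
product at most
$$
\prod_{l=1}^{h-1} \frac{h+2u-l}{l} = \binom{h+2u-1}{2u} \leq \binom{m}{2u}.
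$$

For $i = p + l$ with $1 \leq l \leq m-p$, we use $x_i \leq (h+2u+l)\delta$ and
$t \geq h\delta$. These factors have product at most
$$
\prod_{l=1}^{m-p} \frac{2u+l}{h+2u+l}
= \binom{h+2u}{2u} \binom{m+u+1}{h}^{-1}
\leq \binom{m}{2u} \binom{m}{h}^{-1}.
$$

We have $\binom{m}{2u} \leq (em/2u)^{2u}$, $\binom{m}{h} \geq 2^m/m$, and
$m \leq \binom{m}{u} \leq (em/u)^u$. Since $e^6/16 < 26$, multiplying the three
estimates gives
$$
\prod_{i=1}^m \frac{|x_i - t|}{x_i}
\leq 2^{-m} \left(\frac{e^6 \delta\, m^6}{16\, u^6}\right)^u
\leq 2^{-m} (26\,\delta)^u \left(\frac{m}{u}\right)^{6u}.
$$
As $\sum_t b_{p+1,t} = \rank A_{h+u}$, the theorem follows from \eqref{EBasic}.

It remains to exclude the possibility $x_p > x_{p+1}$. In that case, replace $x_i$ by
$\max\{x_i, x_p\}$ for each $i > p$. The new sequence is positive and non-decreasing,
and the terms of \eqref{EBasic} with $j \neq p+1$ vanish for the same reasons as
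before. The term $j = p+1$ is now an empty sum, because $x_p = x_{p+1}$. This
contradicts \eqref{EBasic}. \qed

\section{Pointed complexes from modules over complete intersections}

We now attach a pointed complex to a non-free MCM module and control the degrees of
its generators. For a non-zero finitely generated graded module $N$, let $\indeg N$ be
the least $t$ with $N_t \neq 0$.

\begin{defn}
The {\em width} of a non-zero graded MCM $R$-module $M$ is
$$
w(M) := \max\{\,0, \; -\indeg M - \indeg M^*\,\},
$$
where $M^* = \Hom_R(M,R)$.
\end{defn}

The width does not change when $M$ is twisted.

\begin{assumptions} \label{assume2}
In addition to Assumptions \ref{assume1}, in this section we suppose that
\begin{enumerate}
\item $R = S/(f_1, \dots, f_c)$ with $\deg f_i = d_i$ and
$d_1 \geq \dots \geq d_c \geq 2$,
\item $M$ is a graded MCM $R$-module that is not free, and
\item $M_\fp$ is free of rank $r$ for each homogeneous prime $\fp \neq \fm$.
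\end{enumerate}
\end{assumptions}

\subsection{An intermediate ring}

The module $M$ has finite projective dimension over $S$ and infinite projective
dimension over $R$. Let $s$ be the largest integer such that $M$ has finite projective
dimension over
$$
Q := S/(f_1, \dots, f_s).
$$
Then $0 \leq s < c$. Put $g = f_{s+1}$, $d = d_{s+1}$ and $n = c-s$. This choice has
two useful features: $M$ has infinite projective dimension over $Q/g$, and each of
the $n$ equations defining $R$ in $Q$ has degree at most $d$.

Let $F$ be the minimal graded free resolution of $M$ over $Q$. By the
Auslander-Buchsbaum formula, it has length $n$.

\begin{lem} \label{lem:F}
The degrees of any two homogeneous basis elements of $F$ differ by at most
$cd + w(M)$. Moreover,
$$
\sum_i \rank F_i \leq (4d_1)^c \, r.
$$
\end{lem}

\begin{proof}
Let $t$ be the degree of a basis element of $F$. Minimality gives $t \geq \indeg M$.
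Put $D = d_{s+1} + \dots + d_c \leq cd$. We have $\Ext^i_Q(M,Q) = 0$ for $i < n$ and
$\Ext^n_Q(M,Q) \cong M^*(D)$. So $\Hom_Q(F,Q)$, suitably reindexed, is a minimal free
resolution of $M^*(D)$, and $-t \geq \indeg M^* - D$. Thus $t$ lies in the interval
$[\,\indeg M, \; D - \indeg M^*\,]$, whose length is at most $cd + w(M)$.

The sequence $y = y_0, \dots, y_m$ is regular on both $Q$ and $M$. Hence $F/yF$ is the
minimal resolution of $M/yM$ over $Q/(y)$. The module $M/yM$ has length
$r\, d_1 \cdots d_c$. The ring $Q/(y)$ is the quotient of a polynomial ring in $c$
variables by a regular sequence of $s$ forms of degree at least two. By \cite{Tate},
its residue field has Poincar\'e series $(1+q)^c/(1-q^2)^s$, which is bounded
coefficientwise by $(1-q)^{-c}$. The coefficients of the latter series in degrees at
most $c$ add up to $\binom{2c}{c} \leq 4^c$. Filtering $M/yM$ by copies of $k$ now
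gives
$$
\sum_{i=0}^n \rank F_i \leq 4^c \, r\, d_1 \cdots d_c. \qedhere
$$
\end{proof}

\subsection{The twisted periodic endomorphism complex}

We use the construction of Shamash \cite{Shamash} and Eisenbud \cite[\S 7]{Eisenbud}.
Since $gM = 0$, there are $Q$-linear maps $\tau_l: F \to F$ for $l \geq 0$, of
homological degree $2l-1$ and internal degree $ld$, with the following properties.
The map $\tau_0$ is the differential of $F$. If $\chi$ is a variable of homological
degree $-2$ and internal degree $-d$, then
$$
\partial := \sum_{l \geq 0} \tau_l \chi^l
\quad \text{satisfies} \quad \partial^2 = g\chi.
$$
Finally, $\partial$ makes
\begin{equation} \label{EShamash}
F \otimes_Q \frac{(Q/g)[\chi, \chi^{-1}]}{\chi \cdot (Q/g)[\chi]}
\end{equation}
into a free resolution of $M$ over $Q/g$.

Thus $\partial$ is a graded matrix factorization of $g$. Since $g$ vanishes in $R$,
we obtain twisted two-periodic complexes
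$$
P := \left(F \otimes_Q R[\chi, \chi^{-1}], \; \partial\right)
\quad \text{and} \quad
A := \End_{R[\chi, \chi^{-1}]}(P).
$$
The differential of $A$ is the graded commutator with $\partial$.

\begin{prop} \label{prop:End}
Under Assumptions \ref{assume2}, the following hold.
\begin{enumerate}
\item $A$ is a pointed complex, with distinguished cycle $\id_P$.
\item $\rank A_j \leq (4d_1)^{2c}\, r^2$ for all $j$.
\item The degree of each homogeneous basis element of $A_j$ differs from $jd/2$ by at
most $3cd/2 + w(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\phi$ be the matrix unit taking a basis element of $F_i$ of degree $t$ to a basis
element of $F_{i'}$ of degree $t'$. The elements $\phi\chi^{-l}$, for all such $\phi$
and all integers $l$, form an $R$-basis of $A$. The element $\phi\chi^{-l}$ has
homological degree $j = i' - i + 2l$ and internal degree
$$
t' - t + ld = \frac{jd}{2} + (t'-t) - \frac{(i'-i)d}{2}.
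$$
For a given $j$, each $\phi$ occurs with at most one $l$. Also $|i'-i| \leq c$. So (2)
and (3) follow from Lemma \ref{lem:F}.

For (1), let $\fp$ be a homogeneous prime of $R$ with residue field $\kappa$. The
complex $P$ agrees in high homological degrees with the base change of
\eqref{EShamash} to $R$. Therefore
\begin{equation} \label{ETor}
H_j(P \otimes_R \kappa) \cong \Tor_j^{Q/g}(M, \kappa) \quad \text{for $j \gg 0$.}
\end{equation}
Every non-zero homogeneous element of $\kappa[\chi, \chi^{-1}]$ is invertible, where we
use the homological grading. So $P \otimes_R \kappa$ is homotopy equivalent to its
homology over this ring, and
\begin{equation} \label{EEnd}
H(A \otimes_R \kappa) \cong
\End_{\kappa[\chi, \chi^{-1}]}\left(H(P \otimes_R \kappa)\right)
\end{equation}
as algebras.

Suppose $\fp \neq \fm$. Then $M_\fp$ is free over $R_\fp$, and $R$ has finite
projective dimension over $Q/g$. So the groups \eqref{ETor} vanish for $j \gg 0$. By
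periodicity, $P \otimes_R \kappa$ is acyclic, and by \eqref{EEnd} so is
$A \otimes_R \kappa$. Lemma \ref{lem:minimal} shows that $A_\fp$ is contractible.

Suppose $\fp = \fm$. The groups \eqref{ETor} are then non-zero, because $M$ has infinite
projective dimension over $Q/g$. By \eqref{EEnd}, the class of $\id_P$ in
$H_0(A \otimes_R k)$ is non-zero.
\end{proof}

\section{The lower bound on ranks}

We first combine the two preceding sections to bound the rank of a module in terms of
its width. We then compare the width with more familiar invariants of vector bundles.

\subsection{The bound for modules}

No smoothness hypothesis is needed for the general statement.

\begin{thm} \label{MainThm}
Suppose that
\begin{itemize}
\item $R$ is a graded complete intersection over a field, of multidegree
$d_1 \geq \dots \geq d_c \geq 2$,
\item $M$ is a graded MCM $R$-module that is not free, and
\item $m \geq 1$, and $M_\fp$ is free of rank $r$ for every prime $\fp$ of height at
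most $m$.
\end{itemize}
Put $u = 3c + \lceil 2w(M)/d_c \rceil$. If $4u \leq m$, then
\begin{equation} \label{EMain}
r \; \geq \; \frac{2^{m/2}}{d_1^{\,u}} \left(\frac{u}{2m}\right)^{3u}.
\end{equation}
In all cases, $r \geq 2^{m/2}/(d_1m^3)^u$.
\end{thm}

\begin{proof}
We may assume that the field is infinite. The locus where $M$ is not free of rank $r$
is a non-empty closed cone of codimension at least $m+1$. Cut $R$ and $M$ by general
linear forms until $\dim R = m+1$. The resulting ring is a complete intersection of
the same multidegree. The resulting module is MCM, is not free, and is free of rank
$r$ away from $\fm$. Since $\Ext^1_R(M,R) = 0$ for MCM modules over a Gorenstein ring,
dualizing commutes with each of these cuts. So the width is unchanged, and we may
suppose that Assumptions \ref{assume2} hold.

Suppose $4u \leq m$, and let $A$ and $d$ be as in Proposition \ref{prop:End}. Put
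$\delta = d/2$. Since $d \geq d_c$, we have $3c\delta + w(M) \leq u\delta$. So Theorem
\ref{IntroThm1} applies to $A$ and gives
$$
(4d_1)^{2c}\, r^2 \; \geq \; \frac{2^m}{(13\,d_1)^u} \left(\frac{u}{m}\right)^{6u}.
$$
As $2c \leq u$ and $4 \cdot 13 \leq 2^6$, we obtain
$r^2 \geq 2^m d_1^{-2u} (u/2m)^{6u}$. This is \eqref{EMain}.

When $4u \leq m$, the last assertion follows from \eqref{EMain}, because $u \geq 3$.
When $4u > m$, we have $2^{m/2} \leq (d_1m^3)^u$, and the assertion follows from
$r \geq 1$.
\end{proof}

\subsection{Semistable and simple bundles}

From now on, $k$ is algebraically closed and $X = \Proj R$ is smooth of dimension
$m \geq 1$. In particular, $R$ is a normal domain. We normalize slopes so that
$\mu(\cO_X(t)) = t$. We write $\mu_{\max}$ and $\mu_{\min}$ for the largest and smallest
slopes in the Harder-Narasimhan filtration.

\begin{lem} \label{lem:width}
Let $\cE$ be a non-zero ACM bundle on $X$, and put
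$M = \bigoplus_t H^0(X, \cE(t))$ and $w = w(M)$.
\begin{enumerate}
\item $w \leq \mu_{\max}(\cE) - \mu_{\min}(\cE)$.
\item If $w > 0$, then $\Hom(\cE, \cE(-w)) \neq 0$.
\item If $\cE$ is semistable, or $\cE$ is simple, or $M$ is generated in a single
degree, then $w = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $a = \indeg M$ and $a' = \indeg M^*$. Choose non-zero elements $v \in M_a$ and
$\lambda \in (M^*)_{a'}$. They define non-zero maps $\cO_X(-a) \to \cE$ and
$\cE \to \cO_X(a')$. Hence $-a \leq \mu_{\max}(\cE)$ and $\mu_{\min}(\cE) \leq a'$,
which gives (1).

The endomorphism $x \mapsto \lambda(x)v$ of $M$ has degree $a + a'$. It is non-zero
because $M$ is torsion-free. This gives (2).

The semistable case of (3) follows from (1). If $w > 0$, multiplying a non-zero map
$\cE \to \cE(-w)$ by the elements of $R_w$ embeds $R_w$ in $\End(\cE)$. Since
$\dim_k R_w \geq 2$, the bundle $\cE$ is then not simple. Finally, if $M$ is generated
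by $M_a$, then $\lambda(M_a)$ is a non-zero subspace of $R_{a+a'}$, and so
$a + a' \geq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IntroThm2}]
The module $M = \bigoplus_t H^0(X, \cE(t))$ is MCM and is not free. It is free of rank
$\rank \cE$ away from $\fm$, and $w(M) = 0$ by Lemma \ref{lem:width}. Apply Theorem
\ref{MainThm} with $u = 3c$.
\end{proof}

For arbitrary ACM bundles, we obtain a restriction on any exponential failure of
\eqref{EBGS}.

\begin{cor} \label{cor:unstable}
Fix a multidegree $(d_1, \dots, d_c)$ and a real number $\epsilon > 0$. There are
constants $\eta > 0$ and $m_0$ with the following property. If $X$ is a smooth complete
intersection of this multidegree and of dimension $m \geq m_0$, and $\cE$ is a
non-split ACM bundle on $X$ with $\rank \cE \leq 2^{(1/2 - \epsilon)m}$, then
$$
\mu_{\max}(\cE) - \mu_{\min}(\cE) \geq \eta m,
$$
and $\Hom(\cE, \cE(-w)) \neq 0$ for some integer $w \geq \eta m$.
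\end{cor}

\begin{proof}
Choose $0 < \eta \leq 1/8$ so that $\theta \log_2(8d_1/\theta^3) < \epsilon$ for all
$0 < \theta \leq 2\eta$, and take $m_0 \geq 3c/\eta$. Let $w$ be the width of the
module associated to $\cE$, and suppose $w < \eta m$. The integer $u$ of Theorem
\ref{MainThm} then satisfies $u \leq 3c + w \leq 2\eta m \leq m/4$. With
$\theta = u/m$, inequality \eqref{EMain} gives
$$
\frac{1}{m}\log_2 \rank \cE \; \geq \; \frac12 - \theta \log_2(8d_1/\theta^3)
\; > \; \frac12 - \epsilon,
$$
a contradiction. So $w \geq \eta m$, and Lemma \ref{lem:width} applies.
\end{proof}

\begin{ex} \label{ex:sharp}
Suppose that $k$ has characteristic $0$, that $m \geq 3$, and that some $d_i$ is even.
The quadric $z_0^2 + \dots + z_{m+c}^2 = 0$ carries a spinor bundle of rank
$2^{\lfloor (m+c)/2 \rfloor - 1}$. This bundle is stable, ACM and non-split, and its
module of sections is generated in a single degree \cite{Ottaviani}.

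Pull this module back along the flat map $z_j \mapsto z_j^{d_i/2}$, and then reduce it
modulo general forms of the remaining $c-1$ degrees. The result is a non-free MCM
module, generated in a single degree, over the coordinate ring of a smooth complete
intersection of dimension $m$ and multidegree $(d_1, \dots, d_c)$. Its rank is still
$2^{\lfloor (m+c)/2 \rfloor - 1}$. When $c = 1$, the associated bundle is a finite
pull-back of a stable bundle, and so it is also semistable \cite[Lemma 3.2.2]{HL}.

Let $r(m)$ be the least rank of a bundle satisfying the hypotheses of Theorem
\ref{IntroThm2}, as $X$ ranges over the smooth complete intersections of dimension $m$
with this multidegree. The theorem and this example together give
$$
\lim_{m \to \infty} r(m)^{1/m} = \sqrt 2.
$$
\end{ex}

\appendix
\section{Minimal complexes}

Because our complexes are unbounded in both directions, we include a proof of the
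following standard fact.

\begin{lem} \label{lem:minimal}
Let $(R, \fm, k)$ be a Noetherian local ring and let $A$ be a complex of finitely
generated free $R$-modules. There is a degreewise split surjection $A \to A^{\min}$
that is a homotopy equivalence, where $A^{\min}$ is a complex of free modules whose
differential has entries in $\fm$. In particular, if $A \otimes_R k$ is acyclic, then
$A$ is contractible. The analogous statements hold for graded complexes over a
standard graded $k$-algebra.
\end{lem}

\begin{proof}
For each $j$, choose a finite set $E_j \subseteq A_j$ that the differential $\partial$
maps bijectively onto a basis of the boundaries in $A_{j-1} \otimes_R k$. In the
graded case, choose its elements to be homogeneous. The set $E_j \cup \partial E_{j+1}$
is linearly independent modulo $\fm$, so it is part of a basis of $A_j$. These sets
span a contractible subcomplex $C$ that is a direct summand in each degree. Hence
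$A \to A^{\min} := A/C$ is a homotopy equivalence. The differential of
$A^{\min} \otimes_R k$ is zero by construction. If $A \otimes_R k$ is acyclic, then
$A^{\min} \otimes_R k = 0$, and so $A^{\min} = 0$.
\end{proof}

\end{document}
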